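\documentclass[12pt,reqno]{amsart}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fg}{\mathfrak g}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\Pin}{\mathrm{Pin}}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dlog}{dlog}

\begin{document}

\title[Coulomb branches from a four-punctured sphere]{Superconformal Coulomb branches of types $A$, $D$, and $E$ from a four-punctured sphere}
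\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be one of the groups $\SL_n$, $\Spin_{2n}$, $E_6$, $E_7$. We prove that the $K$-theoretic Coulomb branch of superconformal QCD with gauge group $G$ is a character variety of a four-punctured sphere, up to a $\Z_2$-quotient in the spin case. The mapping class group therefore acts on this Coulomb branch. This establishes a prediction of Gaiotto, Moore, and Neitzke, together with S-duality, for these theories at the classical level. The proof combines a gluing theorem for rigid local systems with an analogue for $E_6$ and $E_7$ of Levelt's theorem on hypergeometric monodromy.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Some four-dimensional $\mathcal N=2$ field theories have two very different descriptions. They are gauge theories, specified by a group and a representation. They are also theories of class~S, specified by a simply laced Lie algebra and a punctured surface~\cite{G12}. According to Gaiotto, Moore, and Neitzke~\cite{GMN13}, the Coulomb branch of such a theory on $\mathbb R^3\times S^1$ should be a character variety of the surface. Braverman, Finkelberg, and Nakajima~\cite{BFN18} defined this Coulomb branch from the group and representation alone, which turns the prediction into a mathematical statement. One consequence would be S-duality: a mapping class group acts on a space whose definition involves no surface.

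In type $A_1$, Allegretti and Shan~\cite{AS24a,AS24b} proved a quantized form of the prediction for the four-punctured sphere and the once-punctured torus. With Kim, they extended it to surfaces of genus zero and one~\cite{AKS25,AKS26}. In type $A$ of higher rank, Hollands and Kidwai~\cite{HK17} constructed length-twist coordinates on open parts of the relevant character varieties. In types $D$ and $E$, the surfaces and punctures were found on physical grounds by Chacaltana, Distler, Trimm, and Zhu~\cite{CDT13,CDT14a,CDT14b,CDTZ17}, but we know of no mathematical comparison with Coulomb branches.

Here we prove the prediction, at the classical level, for superconformal QCD in every simply laced type of rank at least two. (The group $E_8$ has no such theory, since its smallest nontrivial representation is the adjoint.) In particular, we obtain S-duality for the gauge groups $E_6$ and~$E_7$.

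\subsection{Character varieties of $S_{0,4}$}

Throughout, $G$ is a complex simple, simply connected, simply laced group of rank $r\geq2$, with center $Z$, maximal torus $T$, and Weyl group $W$. We let $\widetilde G$ be $G$ itself or, if $G=\Spin_{2n}$, the group $\Pin_{2n}$. A \emph{class} is an orbit of $G$ acting on $\widetilde G$ by conjugation. Four classes with $C_1C_2\subset G$ and $C_3C_4\subset G$ determine the relative character variety
\[
X=\{(g_1,g_2,g_3,g_4)\in\overline C_1\times\overline C_2\times\overline C_3\times\overline C_4: g_1g_2g_3g_4=1\}\sslash G
\]
of the four-punctured sphere $S_{0,4}$. It has a symplectic form on its smooth irreducible locus, and it maps to $T/W$ by the conjugacy invariants of $g_1g_2$. The group $Z$ acts on $X$ by conjugating $g_1$ and $g_2$ only.

The pairs $(C_1,C_2)$ and $(C_3,C_4)$ will be taken from Table~\ref{tab}. There $C_{\min}$ is the class of long root elements. A root system in the third column stands for the class of a general element of the connected center of a Levi subgroup of that type. Section~\ref{sec:examples} gives the precise definitions.

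\begin{table}[ht]
\begin{tabular}{c|l|l|l|l}
 & $G$ & first class & second class & matter\\ \hline
(a) & $\SL_n$, $n\geq3$ & scaled pseudoreflections & regular semisimple & $n\cdot\C^n$\\
(b) & $\Spin_{2n}$, $n\geq4$ & unit vectors in $\Pin_{2n}$ & odd regular semisimple & $(n-1)\cdot\C^{2n}$\\
(c) & $\Spin_8$ & $C_{\min}$ & $A_1$ & $\mathbf 8_v+\mathbf 8_s+\mathbf 8_c$\\
(d) & $\Spin_{10}$ & $C_{\min}$ & $2A_1$ & $2\cdot\mathbf{10}+\mathbf{16}$\\
(e) & $\Spin_{12}$ & $C_{\min}$ & $3A_1$ & $3\cdot\mathbf{12}+\frac12\mathbf{32}$\\
(f) & $E_6$ & $C_{\min}$ & $A_2+2A_1$ & $2\cdot\mathbf{27}$\\
(g) & $E_7$ & $C_{\min}$ & $A_3+A_2+A_1$ & $\mathbf{56}+\frac12\mathbf{56}$
\end{tabular}
\caption{Rigid pairs.\label{tab}}
\end{table}

\subsection{$K$-theoretic Coulomb branches}

Let $N=N_1\oplus\dots\oplus N_k$ be a sum of minuscule representations of $G$, and let the flavor torus $F=(\C^*)^k$ scale the summands. Write $\mathcal R_{G,N}$ for the variety of triples of~\cite{BFN18} and $\mathcal O=\C\llbracket z\rrbracket$. Given \emph{masses} $m_1,\dots,m_k\in\C^*$, we specialize the commutative convolution algebra $K^{(G\times F)_{\mathcal O}}(\mathcal R_{G,N})$ at the point of $F$ that acts on $N_j$ by $m_j^{-1}$. The spectrum of the result is the \emph{$K$-theoretic Coulomb branch} $\cM(G,N,m)$. It maps to $T/W$, and the characters of $G$ pull back to the \emph{Wilson lines}. Loop rotation quantizes $\cM(G,N,m)$ and gives it a generically symplectic Poisson structure.

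\subsection{Statement of the main result}

\begin{theorem}\label{thm:main}
Let $(G,N)$ be one of
\[
(\SL_n,\,2n\cdot\C^n),\quad(\Spin_{2n},\,(2n-2)\cdot\C^{2n}),\quad(E_6,\,4\cdot\mathbf{27}),\quad(E_7,\,3\cdot\mathbf{56}),
\]
or one of the theories with spinors
\begin{gather*}
(\Spin_8,\,2\cdot(\mathbf 8_v+\mathbf 8_s+\mathbf 8_c)),\quad(\Spin_8,\,4\cdot\mathbf 8_v+\mathbf 8_s+\mathbf 8_c),\\
(\Spin_{10},\,4\cdot\mathbf{10}+2\cdot\mathbf{16}),\quad(\Spin_{10},\,6\cdot\mathbf{10}+\mathbf{16}),\quad(\Spin_{12},\,6\cdot\mathbf{12}+\mathbf{32}).
\end{gather*}
Let the masses be general, except that one copy of $\mathbf{56}$, or the $\mathbf{32}$, has mass $1$. Then there are two pairs of classes in Table~\ref{tab}, whose matter adds up to $N$, and an isomorphism
\[
X/Z\cong\cM(G,N,m)
\]
over $T/W$ that identifies the symplectic forms. The action of $Z$ on $X$ is trivial unless both pairs come from row \textup{(b)}, where it factors through $\Z_2$.
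\end{theorem}

\begin{theorem}\label{thm:duality}
In each of these cases, the pure mapping class group of $S_{0,4}$, a free group of rank two, acts on $\cM(G,N,m)$ by symplectic automorphisms. Suppose that both pairs come from the same row among \textup{(c)--(g)}. Then:
\begin{enumerate}
\item A symplectic automorphism of $\cM(G,N,m)$ takes each minuscule Wilson line to a monopole operator whose magnetic charge is the highest coroot.
\item The action is faithful for very general masses.
\end{enumerate}
\end{theorem}

These results are deduced from Theorem~\ref{thm:gluing}, which applies to any two \emph{rigid} pairs of classes. It says that gluing them along a curve produces a Coulomb branch whose matter is read off from the locus of reducible local systems. We do not prove a quantized version of these theorems.

Recovering a Coulomb branch from its behavior in codimension one over $T/W$ is a method of~\cite{BFM05,BFN18}; see also~\cite{T21,W26}. The passage from local to global isomorphisms is in the spirit of Knop's work on multiplicity free quasi-Hamiltonian manifolds~\cite{K16}. Rigidity in row~(a) is Levelt's theorem (see~\cite{BH89}). The remaining rows are suggested by the ``free-field fixtures'' of the physics papers cited above.

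\section{Character varieties of a pair of pants}

In this section, we define rigid pairs and describe the associated varieties over the codimension one points of $T/W$.

\subsection{Rigid pairs}

Let $\Phi$ be the root system and $Q\subset P$ the root and weight lattices. We normalize the invariant form by $(\alpha,\alpha)=2$ for $\alpha\in\Phi$. The dual torus is $T_{\ad}=T/Z$, with character lattice $Q$ and cocharacter lattice $P$. Write $x^\chi$ for the character of $T$ given by $\chi\in P$, and put $\Lambda=\C[T]$, $K=\C(T)$, and $\fc=T/W$.

Since $r\geq2$, each root $\alpha$ pairs to $1$ with some element of $Q$. Hence the \emph{root divisor} $p_\alpha=\{x^\alpha=1\}$ is prime. It is fixed pointwise by the reflection $s_\alpha$. The root divisors have complement $T^{\reg}$ and a common image $\Delta\subset\fc$.

We use the following results of Steinberg~\cite{S65,S68}. The variety $\fc=G\sslash G$ is an affine space with the fundamental characters as coordinates. The map $G\to\fc$ is flat, and it is smooth at regular elements. Each fiber consists of finitely many classes, exactly one of them regular. Centralizers in $G$ of semisimple elements of $\widetilde G$ are connected and reductive.

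A \emph{pair} will mean two classes with $C_1C_2\subset G$, where $C_2$ is semisimple and $C_1$ is semisimple or equal to $C_{\min}$. Set
\[
Y=\overline C_1\times C_2,\qquad Y^\circ=C_1\times C_2,\qquad\mu(g_1,g_2)=g_1g_2,
\]
and let $\pi:Y\to\fc$ be induced by $\mu$. The variety $Y$ is affine, normal, and Cohen--Macaulay. The complement of $Y^\circ$ is empty or is the single orbit $\{1\}\times C_2$, and $Y^\circ$ has an invariant volume form. An element of $Z$ acts on $Y$ by multiplying each $g_i$ by a fixed central element, so it acts either trivially or without fixed points. Let $Z_0\subset Z$ be the subgroup acting trivially.

In the right trivialization, the image of $d\mu$ at $y\in Y^\circ$ is $(1-\Ad_{g_1})\fg+\Ad_{g_1}(1-\Ad_{g_2})\fg$. Writing $G_y$ for the stabilizer and $\fg_y$ for its Lie algebra, we get
\begin{equation}\label{eq:dmu}
\operatorname{im}d\mu_y=\fg_y^\perp.
\end{equation}

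\begin{definition}
A \emph{wall} is a prime divisor of $\fc$ whose general point lies under a point of $Y$ with infinite stabilizer. The pair is \emph{rigid} if the following hold.
\begin{enumerate}
\item[(R1)] $\dim Y=\dim G+r$, and general points of $Y$ have central stabilizer.
\item[(R2)] $\pi$ induces an isomorphism $Y\sslash G\cong\fc$.
\item[(R3)] $\Delta$ is not a wall.
\end{enumerate}
We write $\cD(C_1,C_2)$ for the sum of the prime divisors of $T$ lying over walls.
\end{definition}

\subsection{Local structure}

\begin{lemma}\label{lem:free}
Assume \textup{(R1)}. If $G_y$ is finite, then $\mu(y)$ is regular, $\pi$ is smooth at $y$, and $G_y=Z_0$.
\end{lemma}

\begin{proof}
By~\eqref{eq:dmu}, $\mu$ is smooth at $y$ with fiber of dimension $r$. This fiber contains the orbit of $y$ under the centralizer of $\mu(y)$, so the centralizer has dimension $r$. Thus $\mu(y)$ is regular and $\pi$ is smooth at $y$.

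Choose an analytic local section $s$ of $\pi$ through $y$. The map $(g,b)\mapsto g\cdot s(b)$ is a local isomorphism at $(1,\pi(y))$. For $h\in G_y$ we can therefore write $h\cdot s(b)=g(b)\cdot s(b)$, where $g(b)\to1$ as $b\to\pi(y)$. For general $b$ the element $g(b)^{-1}h$ is central by (R1). Hence $h$ is central.
\end{proof}

Let $Y_T=\mu^{-1}(T^{\reg})$. The part of $Y$ over $\fc\setminus\Delta$ is $G\times^{N(T)}Y_T$. So $Y_T\cap Y^\circ$ is smooth of dimension $\dim Y-|\Phi|$, and its points have stabilizers in $T$. Only finitely many such stabilizers occur. By~\eqref{eq:dmu}, the locus fixed by a subtorus $S$ maps into finitely many cosets of the subtorus orthogonal to $S$. In particular, stabilizers over a general point of any divisor in $T^{\reg}$ have dimension at most one.

\begin{lemma}\label{lem:slice}
Assume \textup{(R1)}. Let $y\in Y_T\cap Y^\circ$ have closed $T$-orbit and $\dim G_y=1$. Then the slice representation at $y$ is $\C^{r-1}\oplus\psi\oplus\psi^{-1}$, where $\C^{r-1}$ is trivial and $\psi:G_y/Z_0\to\C^*$ is an isomorphism. The resulting cocharacter $\chi\in P$ of $T_{\ad}$ is primitive.
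\end{lemma}

\begin{proof}
The slice has dimension $2r-(r-1)=r+1$. By~\eqref{eq:dmu} it has a trivial quotient of dimension $r-1$. Its determinant is trivial, because $Y^\circ$ has an invariant volume form and $T$ acts on $\fg/\mathfrak t$ with determinant one. So it has the stated form for some character $\psi$. By Luna's slice theorem~\cite{L73}, $\ker\psi$ is the general stabilizer $Z_0$. Finally, $G_y\cap Z=Z_0$, so $\chi$ is injective.
\end{proof}

Write $\C[Y_T]^Z=\bigoplus_{\lambda\in Q}R_\lambda$ for the decomposition into $T$-weight spaces. For a prime divisor $p\subset T$, let $f_p\in\Lambda$ be an equation of $p$, and let a subscript $p$ denote localization at $p$. Put
\[
d_\chi(\lambda,\lambda')=\tfrac12\bigl(|(\chi,\lambda)|+|(\chi,\lambda')|-|(\chi,\lambda+\lambda')|\bigr).
\]

\begin{proposition}\label{prop:local}
Let the pair be rigid, and let $p$ be a prime divisor of $T$ that is not a root divisor. Each $R_{\lambda,p}$ is free of rank one over $\Lambda_p$. If $p$ does not lie over a wall, then $R_{\lambda,p}R_{\lambda',p}=R_{\lambda+\lambda',p}$. If it does, then $p=\{x^\chi=c\}$ for a primitive $\chi\in P$ and a constant $c$, and
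\[
R_{\lambda,p}R_{\lambda',p}=f_p^{\,d_\chi(\lambda,\lambda')}R_{\lambda+\lambda',p}.
\]
\end{proposition}

\begin{proof}
By (R2) we have $Y_T\sslash T=T^{\reg}$. If $p$ does not lie over a wall, Lemma~\ref{lem:free} and the slice theorem show that $Y_T$ is a $T/Z_0$-torsor near a general point of $p$. Otherwise Lemma~\ref{lem:slice} applies to the closed orbit over such a point. Then $Y_T$ is \'etale locally $T\times^{G_y}(\C^{r-1}\times\C^2)$, with coordinates $a,b$ on $\C^2$. The locus $a=b=0$ maps onto $p$. So $p$ is a coset of $\ker x^\chi$ and has local equation $ab$. Up to units, the functions of weight $\lambda$ are generated by $a^{(\chi,\lambda)}$ or $b^{-(\chi,\lambda)}$, according to the sign of $(\chi,\lambda)$. The formula follows.
\end{proof}

\subsection{A dimension estimate}

We recall the quasi-Hamiltonian $2$-forms of~\cite{AMM98}; see~\cite{BY15} for complex and disconnected groups. A class $C$ carries the form
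\[
\omega_C(\xi\cdot g,\xi'\cdot g)=\tfrac12\bigl((\Ad_g-\Ad_g^{-1})\xi,\xi'\bigr),
\]
with moment map the inclusion. A product of two such spaces has moment map $\mu_1\mu_2$ and form $\omega_1+\omega_2+\frac12(\mu_1^{-1}d\mu_1,d\mu_2\,\mu_2^{-1})$. In every case $\omega$ is invariant, it is nondegenerate where $\mu=1$, and
\begin{equation}\label{eq:moment}
\iota_\xi\omega=\tfrac12(\mu^{-1}d\mu+d\mu\,\mu^{-1},\xi).
\end{equation}
Call a constructible set \emph{isotropic} if $\omega$ vanishes on each of its smooth subvarieties. By generic smoothness, this can be checked after a surjective pullback.

\begin{lemma}\label{lem:isotropic}
If $s\in\widetilde G$ is semisimple and normalizes a unipotent subgroup $U\subset G$, then $C\cap sU$ is isotropic in any class $C$.
\end{lemma}

\begin{proof}
The form $(\,,)$ vanishes on $\mathfrak u$, so by~\eqref{eq:moment} the $U$-orbit directions are in the kernel of $\omega_C$ on $C\cap sU$. Every element of $sU$ is $U$-conjugate into $sU^s$, so we need only treat $C\cap sU^s$. This is a finite union of sets $s\exp(O\cap\mathfrak u^s)$, with $O$ a nilpotent orbit in $\fg^s$.

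At $s\exp(e)$ the form is $(\sinh(\ad e)\xi,\xi')$, where $\xi,\xi'\in\fg^s$ and $[e,\xi],[e,\xi']\in\mathfrak u^s$. For $k\geq1$ we have $((\ad e)^{2k+1}\xi,\xi')=-((\ad e)^{2k-1}[e,\xi],[e,\xi'])=0$. The remaining term is the Kirillov--Kostant form. It vanishes because the intersection of $O$ with the nilradical of a Borel subalgebra is Lagrangian, and subvarieties of isotropic varieties are isotropic (\cite{CG97}, Theorem~3.3.7 and Proposition~1.3.30).
\end{proof}

\begin{proposition}\label{prop:dimension}
For a rigid pair and any class $C\subset G$, we have $\dim\mu^{-1}(C)\leq\frac12(\dim Y+\dim C)$.
\end{proposition}

\begin{proof}
Identify $\mu^{-1}(C)\cap Y^\circ$ with the set $V$ of triples in $C_1\times C_2\times C^{-1}$ with product $1$. By (R2), all orbit closures of points of $V$ in $\widetilde G^3$ contain the same closed orbit, say that of $\ell=(\ell_1,\ell_2,\ell_3)$. By the Hilbert--Mumford criterion, $V$ is a finite union of sets $G\cdot V'$ with $V'=V\cap\prod_i\ell_iU$. Here $U$ is the unipotent group contracted by a cocharacter that centralizes $\ell$.

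On $V'$ the cross terms of $\omega$ pair $\mathfrak u$ with $\mathfrak u$, so they vanish. The forms of the three classes vanish by Lemma~\ref{lem:isotropic}, applied to the group generated by $U$ and the unipotent part of $\ell_i$. By~\eqref{eq:moment}, $G\cdot V'$ is isotropic too. Since $\omega$ is nondegenerate along $V$, the bound follows. The same argument with $C_1$ replaced by $\{1\}$ handles $Y\setminus Y^\circ$.
\end{proof}

\section{$K$-theoretic Coulomb branches}

In this section, we recall the description of $\cM(G,N,m)$ in codimension one. The \emph{mass divisor} is
\[
\cD(N,m)=\sum_{j,\chi}\{x^\chi=m_j\},
\]
where $\chi$ runs through the weights of $N_j$. Minuscule weights are primitive and are not roots, so each summand is prime and none is a root divisor. We say that a pair has \emph{matter} $N$ if $\cD(C_1,C_2)=\cD(N,m)$ for some $m$. For a self-dual representation $V$, the entry $\frac12V$ in Table~\ref{tab} stands for the divisor $\frac12\cD(V,1)$.

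Let $K[Q]$ be the group algebra with basis $D^\lambda$, on which $W$ acts by $w(x^\chi D^\lambda)=x^{w\chi}D^{w\lambda}$. Put $\cA=\C[\cM(G,N,m)]\otimes_{\C[\fc]}\Lambda$.

\begin{proposition}[\cite{BFM05,BFN18,W26}]\label{prop:coulomb}
The algebra $\cA$ is free over $\Lambda$ and embeds $W$-equivariantly in $K[Q]$. If $p$ is not a root divisor, then
\[
\cA_p=\bigoplus_{\lambda\in Q}\Lambda_p\prod_{j,\chi}(x^\chi-m_j)^{\max(0,-(\chi,\lambda))}D^\lambda.
\]
If $p=p_\alpha$, then $\cA_p=\Lambda_p[Q]\bigl[(D^\alpha-1)/(x^\alpha-1)\bigr]$. Up to normalization, the symplectic form is $\omega_0=\sum_i\dlog D^{\alpha_i}\wedge\dlog x^{\varpi_i}$, where $\alpha_i$ and $\varpi_i$ are the simple roots and fundamental weights.
\end{proposition}

\begin{proof}
These are the $K$-theoretic versions of results in Sections~4 and~5 of~\cite{BFN18}; see also Theorem~2.38 of~\cite{W26}. We recall how they arise. Freeness comes from the cell decomposition of $\mathcal R_{G,N}$. The embedding is $\mathbf z^*(\iota_*)^{-1}$, where $\iota:\mathcal R_{T,N}\to\mathcal R_{G,N}$ is the inclusion and $\mathbf z$ is the zero section.

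By the localization theorem, $\iota_*$ is invertible away from the root divisors. There $\cA$ agrees with the abelian Coulomb branch, whose basis element of charge $\lambda$ maps to the displayed Euler class times $D^\lambda$. Away from the mass divisor, pullback to the zero section identifies $\cA$ with the algebra for $N=0$. By Theorem~2.15 of~\cite{BFM05}, that algebra is given at $p_\alpha$ by the affine blow-up of $T\times T_{\ad}$ along $x^\alpha=D^\alpha=1$. Finally, loop rotation deforms the embedding to one into $q$-difference operators, whose classical limit gives $\omega_0$.
\end{proof}

\section{Calculation of rigid pairs}\label{sec:examples}

In this section, we show that the pairs in Table~\ref{tab} are rigid and compute their walls.

\subsection{Reflections}

\begin{proposition}\label{prop:reflections}
General pairs in rows \textup{(a)} and \textup{(b)} are rigid and have the stated matter, with arbitrary general masses.
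\end{proposition}

\begin{proof}
In both rows, $\dim Y=\dim G+r$ by a direct count. Let $x_i$ be the standard coordinates on $T$.

In row (a), $C_1$ consists of the matrices $c^{-1}(1+v\otimes\xi)$ with $\xi(v)=c^n-1\neq0$, and $C_2$ is the class of $g_2=\operatorname{diag}(b_1,\dots,b_n)$ with distinct $b_j$. Then $Y\sslash G=C_1\sslash T$, and its ring of functions is generated by the products $v_j\xi_j$. The value of $\det(z-cg_1g_2)$ at $z=b_j$ is a nonzero constant times $v_j\xi_j$. So $Y\sslash G\to\fc$ is a closed embedding between varieties of dimension $n-1$, hence an isomorphism. The stabilizer is central unless $v_j=\xi_j=0$ for some $j$, in which case it is infinite. The wall divisor is therefore the sum of the divisors $x_i=b_j/c$.

In row (b), $C_1$ consists of the vectors $v$ with $v^2=1$ in the Clifford algebra. Fix one of them, $v_0$, and a maximal torus $T'\subset T$ of the subgroup $\Spin_{2n-2}$ commuting with it. Then $C_2$ is the class of $g_2=v_0t'$ with $t'\in T'$ general. Its centralizer is $T'$. Its image $\bar g_2\in\mathrm O_{2n}$ has distinct eigenvalues $b_1^{\pm1},\dots,b_{n-1}^{\pm1},1,-1$. Let $a_j,a_j',y_+,y_-$ be the corresponding coordinates of $v$.

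The ring of $Y\sslash G=C_1\sslash T'$ is generated by the $a_ja_j'$ and $y_\pm$, and has dimension $n$. If $s_v$ is the reflection in $v$, then
\[
\det(z-s_v\bar g_2)=\det(z-\bar g_2)\bigl(1+2\langle v,\bar g_2(z-\bar g_2)^{-1}v\rangle\bigr).
\]
At $z=b_j$ and $z=\pm1$, this is a nonzero multiple of $a_ja_j'$ and $y_\pm^2$, respectively. On $\Spin_{2n}$, the characteristic polynomial at $z=\pm1$ is, up to sign, the square of the difference or sum of the half-spin characters. As $\C[Y]$ is a domain, $y_\pm$ also comes from $\C[\fc]$. This proves (R2) as before. The stabilizer is $\{\pm1\}$ unless $a_j=a_j'=0$ for some $j$, in which case it is infinite. The wall divisor is the sum of the divisors $x_i^{\pm1}=b_j$.
\end{proof}

\subsection{Root systems}

For rows (c)--(g), we fix a Levi subgroup $L\supset T$ with root system $\Phi_L$, using Bourbaki's notation.
\begin{itemize}
\item In type $D_n$ with $n=4,5,6$, the positive roots of $L$ are $\epsilon_{2j-1}-\epsilon_{2j}$ for $j\leq n-3$.
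\item In types $E_6$ and $E_7$, $\Phi_L=\Phi\cap\nu^\perp$, where $\nu=\varpi_3+\varpi_5$ and $\nu=\varpi_4$, respectively.
\end{itemize}
Let $t_0$ be a general element of the connected center of $L$, and let $C_2$ be its class.

The \emph{marks} of an irreducible root system are the coefficients of its highest root $\theta$. In all five cases, the degrees of the basic invariants of $W_L$ on $\mathfrak t$ coincide with the marks of $\Phi$. For $D_n$, $E_6$, and $E_7$, both lists are
\begin{equation}\label{eq:marks}
(1,1,1,2,\dots,2),\qquad(1,1,2,2,2,3),\qquad(1,2,2,2,3,3,4).
\end{equation}

Let $\Psi\subset\Phi$ be an irreducible parabolic subsystem with Coxeter number $h$. Put
\[
n(\Psi)=\tfrac12|\Psi\cap\Phi_L|,\qquad\delta(\Psi)=h-1-\operatorname{rk}\Psi.
\]
Thus $\delta=0,\,k-3,\,5,\,10$ for $A_k,D_k,E_6,E_7$, and $n(\Phi)=\delta(\Phi)$. Call $\Psi$ \emph{critical} if it has rank $r-1$ and $n(\Psi)=\delta(\Psi)$.

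\begin{lemma}\label{lem:roots}
We always have $n(\Psi)\geq\delta(\Psi)$. Critical subsystems exist, and each is $\Phi\cap\chi^\perp$ for a minuscule weight $\chi$. For these, $(\Psi,\Psi\cap\Phi_L)$ is $(A_{r-1},\emptyset)$ or is again one of our five cases. The $W$-translates of the divisors $x^\chi=x^\chi(t_0)$ make up the matter in Table~\ref{tab}, and the masses of its full summands are independent characters of $t_0$.
\end{lemma}

\begin{proof}
In type $D_n$, a subsystem $D_k$ on $k$ coordinates contains at least $k-3$ of the $n-3$ positive roots of $L$. This gives the inequality. The critical subsystems correspond to $\chi=\pm\epsilon_i$ with $i\leq2n-6$, and to the half-spin weights with opposite signs in positions $2j-1$ and $2j$ for all $j\leq n-3$. The former give $n-3$ vector representations. The latter give $\mathbf 8_s+\mathbf 8_c$ for $n=4$ and $\mathbf{16}$ for $n=5$. For $n=6$ they are trivial on $t_0$ and give $\frac12\mathbf{32}$. The masses are visibly independent.

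In type $E$ we have $|(\nu,\alpha)|\leq4$ for all roots. Choose simple roots for $\Psi$ on which $\nu$ is nonnegative. The nodes where $\nu$ is nonzero have total mark at most $4$, so the nodes of $\Psi\cap\Phi_L$ have total mark at least $h-5$. Inspection of the diagrams gives
\[
n(A_k)\geq1\ \ (k\geq5),\qquad n(D_4)\geq1,\qquad n(D_5)\geq2,\qquad n(D_6)\geq4,\qquad n(E_6)\geq5.
\]
It also shows that equality forces two roots with disjoint supports in $D_5$, and forces $A_2+2A_1$ in $E_6$. So the critical subsystems are of type $D_5\subset E_6$ and $E_6\subset E_7$. They are orthogonal to weights of $\mathbf{27}$ and $\mathbf{56}$.

Up to duals of the factors, these representations restrict to $L$ as
\begin{align*}
\mathbf{27}&=(3,2,1)+(3,1,2)+(1,2,2)+2\,(3,1,1)+(1,2,1)+(1,1,2)+(1,1,1),\\
\mathbf{56}&=(6,1,2)_0+(4,3,1)_{\pm1}+(1,3,2)_{\pm2}+(4,1,1)_{\pm3},
\end{align*}
where the subscripts are the pairings with $\nu$. The weights of $\mathbf{27}$ orthogonal to exactly two positive roots of $L$ are those of the first two summands. They restrict to the connected center of $L$ as $\frac13(2\alpha_3+\alpha_5)$ and $-\frac13(\alpha_3+2\alpha_5)$, which are independent. The weights of $\mathbf{56}$ orthogonal to exactly five positive roots of $L$ are those with subscript $0$ or $\pm1$. For $t_0=\nu(c)$, they give $\frac12\mathbf{56}$ and one $\mathbf{56}$ of mass $c$.
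\end{proof}

\subsection{The minimal class}

Let $O\subset\fg$ be the minimal nilpotent orbit, so that $C_{\min}=\exp O$ and $Y\sslash G=\overline O\sslash L$. For $\Psi$ as above, of rank $k$, let $M\supset T$ be the corresponding Levi subgroup and $M'$ its derived group. Let $Y_\Psi\subset Y^\circ$ be the product of the minimal unipotent class of $M$ and the $M$-class of $t_0$. The first factor has dimension $2h-2$, so
\begin{equation}\label{eq:dimY}
\dim Y_\Psi=\dim M'+k+2\bigl(\delta(\Psi)-n(\Psi)\bigr).
\end{equation}
In particular, $\dim Y=\dim G+r$.

\begin{lemma}\label{lem:generic}
In each of the five cases, $L/Z$ acts generically freely on $O$. Hence \textup{(R1)} holds.
\end{lemma}

\begin{proof}
The analogous statement for $(A_k,\emptyset)$ holds, since a diagonal matrix commuting with a general nilpotent matrix of rank one is scalar. We proceed by induction on the rank. Choose a critical $\Psi=\Phi\cap\chi^\perp$ and a general point $y\in Y_\Psi$. By induction, $y$ has stabilizer $Z(M)$ in $M$. By~\eqref{eq:dmu} for $M$, the map $Y_\Psi\to t_0M'$ is dominant. So we may assume that $\mu(y)$ is a general point of the divisor $x^\chi=x^\chi(t_0)$, which meets $T^{\reg}$. Then $G_y=Z(M)$, and $G_y/Z=\chi(\C^*)$.

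Near $y$, the variety $Y_T$ is smooth of dimension $2r$. The locus fixed by $\chi$ is $Y_\Psi\cap Y_T$, which has dimension $2r-2$ by~\eqref{eq:dimY}. So $\chi$ acts nontrivially on the tangent space. Its weights there lie in $\{0,\pm1\}$, because $\chi$ is minuscule. Thus it acts faithfully, and general points near $y$ have stabilizer $Z$.
\end{proof}

\begin{lemma}\label{lem:quasifinite}
The map $Y\sslash G\to\fc$ has finite fibers. The walls are the images of the divisors $x^\chi=x^\chi(t_0)$ attached to the critical subsystems.
\end{lemma}

\begin{proof}
Consider a closed orbit in $Y^\circ$. Its stabilizer is reductive, and we can choose a point $y=(\exp e,t_0)$ on it so that a maximal torus $S$ of $G_y$ lies in $T$. Let $M$ be the centralizer of $S$. The elements of $O$ are the nilpotent elements with $(\ad e)^2\fg=\C e\neq0$. Hence $e$ lies in the minimal orbit of a single simple factor of $\operatorname{Lie}M$, with root system $\Psi$ say. The common kernel in $T$ of the roots in $\Psi$ fixes $y$. By maximality of $S$, it follows that $\Psi$ is the whole root system of $M$. So $y\in Y_\Psi$, and its stabilizer in $M'$ is finite.

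By~\eqref{eq:dmu} and~\eqref{eq:dimY}, the map $Y_\Psi\to t_0M'$ is smooth at $y$, with fiber of dimension $k+2(\delta(\Psi)-n(\Psi))$. This fiber contains an orbit of the centralizer of $\mu(y)$ in $M'$, of dimension at least $k$. Lemma~\ref{lem:roots} now forces $n(\Psi)=\delta(\Psi)$. The fiber of $Y_\Psi\to t_0M'\sslash M'$ through $y$ then has dimension $\dim M'$ at $y$, so the orbit $M'\cdot y$ is open in it. There are finitely many $\Psi$, and $t_0M'\sslash M'\to\fc$ is finite. So each fiber of $\pi$ contains finitely many closed orbits.

If a fiber of $\pi$ contains a point with infinite stabilizer, it contains such a point with closed orbit. By the above, it then lies over the image of $t_0M'$ for some $\Psi\neq\Phi$ with $n(\Psi)=\delta(\Psi)$, or over the image of $t_0$. This image is a divisor only if $\Psi$ is critical. Conversely, for critical $\Psi$ we saw in Lemma~\ref{lem:generic} that $Y_\Psi$ dominates $t_0M'$, and all its points have infinite stabilizers.
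\end{proof}

\begin{proposition}\label{prop:minimal}
The pairs in rows \textup{(c)--(g)} are rigid and have the stated matter.
\end{proposition}

\begin{proof}
The three preceding lemmas give everything except (R2). We first show that $Y\sslash G\to\fc$ is \'etale. By Lemma~\ref{lem:quasifinite}, every prime divisor $E\subset Y\sslash G$ dominates a divisor of $\fc$. The fiber of $Y$ over a general point of $E$ contains a point with finite stabilizer. This is clear if $E$ does not dominate a wall, and otherwise it follows from Lemma~\ref{lem:slice}. By Lemma~\ref{lem:free}, $\pi$ is smooth at that point, so our map is \'etale at a general point of $E$. Since $Y\sslash G$ is normal and $\fc$ is smooth, the Zariski--Nagata purity theorem shows that it is \'etale everywhere.

Grade $B=\C[\overline O]^L$ by degree in $e\in\overline O$. The completed local ring of $\fc$ at the image of $t_0$ is $\C\llbracket I_1,\dots,I_r\rrbracket$, where the $I_i$ are basic invariants of $W_L$, of degrees $d_i$. By \'etaleness, this is also the completion of $B$ at the vertex.

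Extend $I_i$ to an invariant polynomial on $\mathfrak l=\operatorname{Lie}L$. An element of $G$ near $t_0$ can be written uniquely as $\exp(\eta)\,t_0\exp(\xi)\exp(-\eta)$ with small $\xi\in\mathfrak l$ and $\eta\in\mathfrak l^\perp$, and there the class function $I_i$ equals $I_i(\xi)$. So it vanishes to order at least $d_i$ at $t_0$. Its image in the completion of $B$ therefore has no terms of degree less than $d_i$. Consequently
\[
\dim B_{\leq k}\leq\#\Bigl\{(n_i)\in\Z_{\geq0}^r:\sum_i n_id_i\leq k\Bigr\}.
\]

On the other hand, let $a_i=(\varpi_i,\theta)$ be the marks. An element $e\in O$ satisfies $e^{a_i+1}=0$ in the $i$th fundamental representation. So the character of that representation, evaluated at $\exp(e)t_0$, lies in $B_{\leq a_i}$. These $r$ functions are algebraically independent because $\pi$ is dominant. By~\eqref{eq:marks}, the $a_i$ agree with the $d_i$ up to order. The monomials in the fundamental characters thus attain the upper bound above for every $k$, and $B=\C[\fc]$.
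\end{proof}

\section{Proof of the main result}

In this section, we glue two rigid pairs and compare the result with a Coulomb branch.

\subsection{The gluing theorem}

\begin{theorem}\label{thm:gluing}
Let $(C_1,C_2)$ and $(C_3,C_4)$ be rigid pairs, and let $j$ denote inversion on $T$. Suppose that
\[
\cD(C_1,C_2)+j^*\cD(C_3,C_4)=\cD(N,m).
\]
Then there is an isomorphism $X/Z\cong\cM(G,N,m)$ over $\fc$ that identifies the symplectic forms.
\end{theorem}

We use primes for objects attached to the second pair. Let $\widetilde X\subset Y\times Y'$ be the subscheme defined by $\mu\mu'=1$, so that $X=\widetilde X\sslash G$. Put $\cB=\C[X/Z]\otimes_{\C[\fc]}\Lambda$.

\begin{lemma}\label{lem:flat}
The fibers of $\widetilde X\to\fc$ have dimension $\dim G+r$, and $\cB$ is flat over $\Lambda$.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:dimension}, the part of $\widetilde X$ where $\mu$ lies in a given class $C$ has dimension at most
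\[
\dim\mu^{-1}(C)+\dim\mu'^{-1}(C^{-1})-\dim C\leq\dim G+r.
\]
The same bound then holds for each fiber over $\fc$. But $\widetilde X$ is locally cut out by $\dim G$ equations in a Cohen--Macaulay variety of dimension $2\dim G+2r$. So it is Cohen--Macaulay of pure dimension $\dim G+2r$, and it is flat over the smooth variety $\fc$. Finally, $\C[X/Z]$ is a direct summand of $\C[\widetilde X]$.
\end{proof}

Over $T^{\reg}$ we have
\begin{equation}\label{eq:B}
\cB|_{T^{\reg}}=\bigoplus_{\lambda\in Q}R_\lambda\otimes_{\C[T^{\reg}]}j^*R'_{-\lambda}.
\end{equation}
By Proposition~\ref{prop:local}, $\cB\otimes_\Lambda K$ is therefore the algebra of functions on a $T_{\ad}$-torsor over $K$. A \emph{frame} will mean a choice of nonzero elements $D^\lambda$ of degree $\lambda$ with $D^\lambda D^{\lambda'}=D^{\lambda+\lambda'}$. A frame identifies $\cB\otimes K$ with $K[Q]$, and two frames differ by a homomorphism $Q\to K^\times$.

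\begin{lemma}\label{lem:rootdivisor}
For $p=p_\alpha$, there is a frame consisting of units of $\cB_p$. For any such frame there is $u_\alpha\in\Lambda_p^\times$ with
\[
\cB_p=\Lambda_p[Q]\bigl[(D^\alpha-u_\alpha)/(x^\alpha-1)\bigr].
\]
\end{lemma}

\begin{proof}
Let $U_\alpha(y)$ parametrize the root subgroup. For $t$ near a general point of $p$, the element $\gamma(t)=tU_\alpha(1)$ is regular. A computation in the Levi subgroup with roots $\pm\alpha$ shows that its centralizer in $G/Z$ is
\[
J_t=\{hU_\alpha(y):h\in T_{\ad},\ \alpha(h)^{-1}-1=y(\alpha(t)^{-1}-1)\}.
\]
These groups form a smooth commutative group scheme $J$ over $\Lambda_p$, with algebra of functions $\Lambda_p[Q][(D^\alpha-1)/(x^\alpha-1)]$.

By (R2), (R3), Lemma~\ref{lem:free}, and the slice theorem, $Y/Z$ and $Y'/Z$ are $G/Z$-torsors over a neighborhood of a general point of $\Delta$. There $\mu$ and $\mu'$ take regular values. So $\mu^{-1}(\gamma(t))/Z$ and $\mu'^{-1}(\gamma(t)^{-1})/Z$ form $J$-torsors. The quotient of their product by $J$ is $\operatorname{Spec}\cB_p$, which is thus a $J$-torsor. When $\alpha(t)\neq1$, the element $\gamma(t)$ is conjugate to $t$ under the root subgroup. So the grading~\eqref{eq:B} is the one induced by the projection $J\to T_{\ad}$.

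The induced $T_{\ad}$-torsor over the local ring $\Lambda_p$ is trivial, which gives a frame of units. After an \'etale extension trivializing the $J$-torsor, any frame of units differs from the standard one by unit scalars. The formula therefore holds after this extension, and $D^\alpha$ becomes a scalar modulo $p$. It is then already a scalar modulo $p$. We lift this scalar to $u_\alpha$, and the formula descends.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gluing}]
\emph{Step 1: matching divisors.} Fix a frame. For $p$ not a root divisor, write $\cB_p=\bigoplus\Lambda_pf_p^{n_p(\lambda)}D^\lambda$, and define $n_p^0(\lambda)$ in the same way for $\cA_p$. By Propositions~\ref{prop:local} and~\ref{prop:coulomb} and our hypothesis, the two expressions
\[
n_p(\lambda)+n_p(\lambda')-n_p(\lambda+\lambda'),\qquad n_p^0(\lambda)+n_p^0(\lambda')-n_p^0(\lambda+\lambda')
\]
are equal. Indeed, both are $d_\chi(\lambda,\lambda')$ times the multiplicity of $p$ in $\cD(N,m)$. So $n_p-n_p^0$ is a homomorphism $Q\to\Z$, and it vanishes for almost all $p$.

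Since $\Lambda$ is factorial, we can change the frame so that $\cB_p=\cA_p$ for all these $p$, and so that the frame consists of units at every root divisor. We may still rescale it by homomorphisms $Q\to\Lambda^\times$.

\emph{Step 2: matching Weyl group actions.} The action of $W$ on $\cB$ has the form $w(D^\lambda)=c_w(\lambda)D^{w\lambda}$ with $c_w(\lambda)\in K^\times$. It takes $\cB_p$ to $\cB_{wp}$, and the conditions of Step~1 are $W$-invariant. So $c_w(\lambda)$ has no zeros or poles, and it lies in $\Lambda^\times$. The reflection $s_\alpha$ acts trivially on $\cB/(x^\alpha-1)$. With Lemma~\ref{lem:rootdivisor}, this gives
\begin{equation}\label{eq:u}
c_{s_\alpha}(\lambda)\equiv u_\alpha^{(\lambda,\alpha)}\pmod{x^\alpha-1}.
\end{equation}
Taking $(\lambda,\alpha)=1$, we see that $u_\alpha$ can be chosen in $\Lambda^\times$. Rescale each $D^{\alpha_i}$ by $u_{\alpha_i}^{-1}$. Then $c_{s_i}(\lambda)$ is a unit equal to $1$ on $p_{\alpha_i}$, so
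\[
s_i(D^\lambda)=x^{e_i(\lambda)\alpha_i}D^{s_i\lambda}
\]
for homomorphisms $e_i:Q\to\Z$. Put $e_{il}=e_i(\alpha_l)$.

The relation $s_i^2=1$ gives $e_{ii}=0$. For distinct nonadjacent nodes, $s_is_l=s_ls_i$ gives $e_{il}=0$. For adjacent nodes, compare the coefficients of $\alpha_l$ in the exponents of $x$ in $s_is_ls_iD^\lambda$ and $s_ls_is_lD^\lambda$. This gives
\[
e_i(\lambda)+e_l(s_i\lambda)=e_i(s_l\lambda)+e_l(s_is_l\lambda),
\]
that is, $e_{il}+e_{li}=0$. The Dynkin diagram is a tree, so there are integers $k_i$ with $k_i-k_l=e_{il}$ along every edge. Replacing each $D^{\alpha_i}$ by $x^{k_i\alpha_i}D^{\alpha_i}$ changes $e_{il}$ to $e_{il}+k_l-k_i=0$ along edges, and leaves the other $e_{il}$ equal to zero.

Now $c_w=1$ for all $w$. By~\eqref{eq:u}, we may take $u_\alpha=1$ for all roots. So $\cB_p=\cA_p$ for every prime divisor $p$. A flat $\Lambda$-module is the intersection of its localizations at height one primes, so Lemma~\ref{lem:flat} gives $\cB=\cA$. Taking $W$-invariants yields the isomorphism.

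\emph{Step 3: matching symplectic forms.} Let $\omega$ be the form on $X/Z$, pulled back to the complement of the root and mass divisors. It is induced by the sum of the forms on $Y_T$ and $Y_T'$. By~\eqref{eq:moment}, and with a suitable choice of sign for $\omega_0$, the forms $\omega$ and $\omega_0$ have the same contractions with the $T_{\ad}$-action. Both are invariant under this action and under $W$. So $\eta=\omega-\omega_0$ is the pullback of a $W$-invariant rational $2$-form on $T$.

There is an anti-automorphism $\tau$ of $\widetilde G$ that fixes $T$ pointwise and preserves each $C_i$. For $\widetilde G=G$, compose inversion with a Chevalley involution. For $\Pin_{2n}$, compose inversion with the automorphism induced by the isometry exchanging each standard isotropic basis vector with its dual. This fixes $v_0T'$ pointwise for a suitable $v_0$, and every odd semisimple class meets $v_0T'$.

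The map $(g_1,g_2)\mapsto(\tau g_2,\tau g_1)$ reverses the $2$-form, as one sees from its definition. The braiding $(a,b)\mapsto(aba^{-1},a)$ preserves it (\cite{AMM98}, Theorem~6.2). Their composite is an automorphism $\phi$ of $Y$ satisfying $\mu\phi=\tau\mu$ and $\phi(g\cdot y)=\tau(g)^{-1}\cdot\phi(y)$. Applying this construction to both pairs gives a $\Lambda$-linear automorphism of $\cB$ with $\phi^*\omega=-\omega$ and $\phi^*D^\lambda=h_\lambda D^{-\lambda}$ for some $h_\lambda\in K^\times$.

Since $\phi$ preserves every $\cB_p$, the function $h_\lambda$ is a unit of $\Lambda$ times $\prod_{j,\chi}(x^\chi-m_j)^{(\chi,\lambda)}$. As $\dlog(x^\chi-m_j)\wedge\dlog x^\chi=0$, we get $\phi^*\omega_0=-\omega_0+\kappa$ for a translation invariant form $\kappa$ on $T$. From $\phi^*\eta=\eta$ it follows that $2\eta=-\kappa$. So $\eta$ is an element of $(\bigwedge^2\mathfrak t^*)^W=0$.
\end{proof}

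\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:gluing} to the pairs of Propositions~\ref{prop:reflections} and~\ref{prop:minimal}. Inversion on $T$ only inverts the masses. Use the same row twice, or combine row (b) with row (c) or (d). In rows (e) and (g), the two halves add up to a full representation of mass~$1$.

The group $Z$ acts trivially on a pair contained in $G$. Its actions on $X$ through the two pairs are mutually inverse, so it acts trivially on $X$ unless both pairs come from row (b). In that case it acts through $Z/\{\pm1\}$.
\end{proof}

\subsection{Dualities}

\begin{proof}[Proof of Theorem~\ref{thm:duality}]
The pure mapping class group acts on $X$ by compositions of braidings. These preserve the symplectic form and commute with $Z$. Theorem~\ref{thm:main} transports the action to $\cM(G,N,m)$.

(1) Since $C_1=C_3$, the braid
\[
\sigma(g_1,g_2,g_3,g_4)=\bigl(g_2g_3g_2^{-1},\ g_2,\ (g_2g_3)^{-1}g_1(g_2g_3),\ g_4\bigr)
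\]
is a symplectic automorphism of $X$. For a minuscule representation $V$, it takes the Wilson line $\Tr_V(g_1g_2)$ to $\Tr_V(g_2g_3)$. Write $g_3=\exp e$, so that $e^2=0$ on $V$. Define $\zeta\in\fg$ by $(\zeta,\xi)=\Tr_V(g_2\xi)$ for $\xi\in\fg$. Then
\[
\Tr_V(g_2g_3)=\Tr_V(g_2)+(\zeta,e).
\]
Expanding in root components, we see that this function has the form $f_0+\sum_{\beta\in\Phi}f_\beta D^\beta$. It remains to show that the root components of $\zeta$ on $Y_T$, and of $e$ on $Y_T'$, are nonzero.

We have $\zeta\neq0$, since otherwise $\Tr_V(g_1g_2)$ would be constant. If one root component of $\zeta$ vanished identically, all would, by $W$-symmetry. Then $\zeta$ would commute with both $g_1g_2$ and $g_2$, contradicting (R1). The same argument applies to $e$, which commutes with $g_3$. Hence every $f_\beta$ is nonzero.

(2) Let $C_2$ and $C_4$ be the classes of $t_0$ and $t_0'$. First take $t_0'=t_0^{-1}$. Choose a root subgroup $\SL_2$ for a root outside $\Phi_L$, and write $t_0=zh$ with $h\in\SL_2$ and $z$ centralizing it. Let $X_2$ be the relative $\SL_2$-character variety of $S_{0,4}$ with traces $(2,\Tr h,2,\Tr h)$. The assignment
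\[
(h_1,h_2,h_3,h_4)\mapsto(h_1,zh_2,h_3,z^{-1}h_4)
\]
defines an equivariant map $X_2\to X$, which is finite by~\cite{V96}. If a mapping class acts trivially on $X$, some positive power of it therefore acts trivially on $X_2$. The group is torsion free and acts faithfully on $X_2$ (\cite{CL09}, Theorem~3.1). So it acts faithfully on $X$.

Now let $(t_0,t_0')$ vary. The total space of the varieties $\widetilde X$ is locally cut out by $\dim G$ equations, and its fibers have the expected dimension by Lemma~\ref{lem:flat}. So each of its components dominates the parameter space. A nontrivial mapping class moves some invariant function on a nonempty open subset of the total space. Hence it acts nontrivially for general $(t_0,t_0')$. As the group is countable, this proves (2).
\end{proof}

Loop rotation gives a quantization of each character variety in Theorem~\ref{thm:main}. We expect it to agree with the one defined by the quantum group of $G$, as it does for $\SL_2$ in~\cite{AS24a}. This would lift Theorem~\ref{thm:duality} to quantized Coulomb branches. We also expect that gluing along non-generic conjugacy classes will produce the non-simply laced gauge groups, as predicted for $F_4$ in~\cite{CDT14a}. Neither statement is proved here.

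\end{document}
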